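\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rems}{Remarks}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Lat}{\mathbb L}
\newcommand{\Dir}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newcommand{\Ku}{\mathrm{Ku}}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[Diffusion in a slowly fluctuating planar flow]{The Percolation Exponent $7/10$ for Diffusion in a Slowly Fluctuating Planar Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
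A passive tracer is carried, without molecular diffusion, by an incompressible planar flow. The stream function interpolates independent uniform variables on the triangular lattice, each refreshed at rate $\eps$. The diffusion constant is shown to exist and to equal $\eps^{3/10+o(1)}$ as $\eps\to0$. In terms of the Kubo number this is the law $\Ku^{7/10}$ predicted by Gruzinov, Isichenko and Kalda.
\end{abstract}
\maketitle

\section{Introduction}

A long standing problem of turbulent transport is to find the diffusion constant of a tracer in a two dimensional random flow that changes very slowly. It arises for guiding centers in a strongly magnetized plasma. The frozen flow traps the tracer on a closed streamline, so all transport is due to the slow change. Let $\eps$ be the rate of change, in units where the speed and the correlation length are of order one. Closure approximations that ignore trapping give the Bohm law $D\sim1$ \cite{TM}. In 1990 Gruzinov, Isichenko and Kalda \cite{GIK} predicted instead that $D\sim\eps^{3/10}$; see the review \cite{I} and the simulations in \cite{RM}.

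Their reasoning comes from percolation. Streamlines of diameter $\lambda$ occur only within $\lambda^{-3/4}$ of the critical level of the stream function. They have length $\lambda^{7/4}$ and fill a fraction $\lambda^{-1}$ of the plane. They are reconnected after a time $\eps^{-1}\lambda^{-3/4}$. The most effective ones survive for about one revolution, so that $\lambda=\eps^{-2/5}$. Treating successive flights as independent gives $D\sim\lambda^{-1}\lambda^2/\lambda^{7/4}=\eps^{3/10}$.

The last step is the main obstacle to a proof, even when the percolation exponents are known. Only a vanishing fraction of the medium is renewed during one flight. Successive flights therefore take place in almost the same environment, and they might cancel or reinforce each other over many scales.

Rigorous work has dealt with neighboring questions. Homogenization at fixed $\eps$ is known for classes of Markovian flows with a spectral gap \cite{CX,FK}. Boundedness of the level lines of lattice random fields was proved in \cite{AM}. For steady flows with small molecular diffusion, a different problem with a different exponent, Fannjiang and Papanicolaou \cite{FP} combined variational principles with scaling hypotheses from percolation. I know of no flow for which the exponent $3/10$ has been proved.

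The aim of this paper is to prove it for one natural flow. The approach is adapted from Schenker's analysis \cite{S} of a localized quantum particle set free by Markovian noise, which builds on \cite{P,KS}. There, particle and environment are described by one accretive generator on an augmented space. The noise damps only part of that space, and the conservative motion passes the damping on to the rest. The weak noise asymptotics are found by inverting the frozen generator, which localization permits, and measuring the response of the inverse to the noise. In our problem localization is critical and the inverse does not exist. We use the frozen resolvent at the time scale of one flight instead, and control its response by counting pivotal sites.

Specifically, let $\Lat\subset\R^2$ be the triangular lattice with unit edges.
\begin{enumerate}
\item The variables $\omega_z(t)$, $z\in\Lat$, are independent stationary processes. Each is uniform on $[-1,1]$ and is replaced by an independent sample at rate $\eps\in(0,1]$.
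\item The stream function $\psi_\omega$ is affine on each triangle and equals $\omega_z$ at $z$. The velocity is $\mathbf u=(\partial_2\psi_\omega,-\partial_1\psi_\omega)$.
\item The tracer solves $\dot X_t=\mathbf u(X_t,\omega(t))$. Its starting point is uniform in a unit cell and independent of the environment.
\end{enumerate}
The speed is bounded. Almost surely the tracer never lies on a streamline through a vertex, so its motion is well defined. The flow preserves area.

\begin{thm}[Diffusive scaling]\label{thm:exist}
There is a number $D(\eps)$ such that, for all $t\ge0$,
\[
\bigl|\,\E|X_t-X_0|^2-4D(\eps)t\,\bigr|\le C\eps^{-2}.
\]
\end{thm}

\begin{thm}[The percolation law]\label{thm:main}
As $\eps\to0$, $\ D(\eps)=\eps^{3/10+o(1)}$.
\end{thm}

\begin{rems}
a) If the refresh rate is one and the velocity is multiplied by the Kubo number $\Ku$, the diffusion constant is $\Ku\,D(1/\Ku)=\Ku^{7/10+o(1)}$. In particular the Bohm law fails. b) The limit $t\to\infty$ is taken first, and no scaling hypothesis is assumed. The published percolation theorems that we use are listed in \S\ref{sec:input}.
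\end{rems}

The remaining sections are arranged as follows.
\begin{enumerate}
\item In \S\ref{sec:results} we describe the streamlines and state the main estimate, Theorem \ref{thm:res}.
\item In \S\ref{sec:aug} we set up the augmented space, prove Theorem \ref{thm:exist}, and reduce Theorem \ref{thm:main} to that estimate.
\item \S\ref{sec:proof} contains the proof of the estimate.
\item The geometric statements are proved in three appendices.
\end{enumerate}

The original prediction concerned generic smooth flows. The proof below relies on the exponents of the triangular lattice and on the refresh dynamics, so it leaves the following statement open.

\begin{conj}[\cite{GIK}]
The same exponent holds for the stream function $\psi(x,\eps t)$, where $\psi$ is a smooth, stationary, spatially isotropic Gaussian field with positive and rapidly decaying covariance.
\end{conj}

\section{General results}\label{sec:results}

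\subsection{Level lines and scales}
Given a level $h$, call a site $z$ black if $\omega_z>h$ and white otherwise. This is site percolation with density $(1-h)/2$, which is critical at $h=0$. The level set $\{\psi_\omega=h\}$ consists of disjoint polygonal curves, and these cross exactly the edges whose ends differ in color. An \emph{arc} is a connected piece of such a curve. Its \emph{steps} are the triangles it visits. A small disc meets at most six triangles, so an arc with $n\ge7$ steps takes time at least $cn$ to traverse.

If $s$ denotes time along the streamlines, then $dx=dh\,ds$. The time $\tau_\Delta(h)$ spent in a triangle $\Delta$ is at most $C/\osc_\Delta\psi$. It follows that
\begin{equation}\label{eq:tau}
\E\int\tau_\Delta(h)^2\,dh\le C,\qquad
\E\bigl(\tau_\Delta(h)^2\bigm|\text{colors at level }h\bigr)\le C\quad(|h|\le\tfrac12).
\end{equation}
For the second bound, note that a crossed triangle has oscillation less than $y$ with conditional probability $O(y^3)$.

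Fix a small $\delta>0$ and put
\[
\lambda=\lceil\eps^{-2/5}\rceil,\quad T=\lambda^{7/4},\quad h_0=\lambda^{-3/4-\delta},\quad r_0=\lambda^{1-\delta},\quad \eta=\eps^3,\quad N=\lambda^{10}.
\]
We write $X\preceq Y$ if $X\le C_\delta\lambda^{C\delta}Y$, where $C$ is an absolute constant. A quantity is \emph{negligible} if it is $O(\lambda^{-m})$ for every $m$. An event is \emph{overwhelming} if its complement has negligible probability, uniformly in $h$. Negligible additive errors are omitted from estimates.

Unless stated otherwise, the environment is periodized and we work on the torus $\R^2/N\Lat$. Every level curve is then a loop. A loop that is not contractible is assigned infinite diameter.

Let $H_z$ be the hexagon formed by the six triangles at $z$. Outside $H_z$ the level set contains at most three arcs with both ends on $\partial H_z$. We call them the \emph{outer arcs} at $z$. They do not depend on $\omega_z$. The \emph{importance} $\rho(z)$ is the least $\rho\ge2$ such that all but at most one of them lie within distance $\rho$ of $z$. If $\rho(z)$ is large, four arms of alternating colors run from $H_z$ to distance $\rho(z)-2$.

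\subsection{Percolation input}\label{sec:input}
Let $a_2=1/4$ and $a_4=5/4$, and let $\xi(h)$ be the correlation length. Facts (P1)--(P4) are the standard results of Smirnov and Werner \cite{SW} and Kesten \cite{K}; see \cite{N} for an exposition. In them, $\beta>0$ is arbitrary.
\begin{enumerate}
\item[(P1)] For $j=2,4$ and every $h$, an annulus with radii $1\le r<R$ is crossed by $j$ alternating arms with probability at most $C_\beta(r/R)^{a_j-\beta}$.
\item[(P2)] We have $\xi(h)=|h|^{-4/3+o(1)}$ as $h\to0$, and $\xi$ is bounded away from $h=0$. A given triangle lies on a level curve of diameter at least $R$ with probability at most $Ce^{-cR/\xi(h)}$.
\item[(P3)] At scales $R\le C\xi(h)$ the Russo--Seymour--Welsh (RSW) bounds hold. Two arms of opposite colors run from a given edge to distance $R$, with prescribed well separated landing areas, with probability at least $c_\beta R^{-1/4-\beta}$. By the generalized FKG inequality, they can be joined at constant cost to crossings of the respective colors in disjoint corridors of size $R$.
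\item[(P4)] Let $q_\lambda^{-1}$ be $\lambda^2$ times the critical probability of four alternating arms from a site to distance $\lambda$. Then $q_\lambda=\lambda^{-3/4+o(1)}$. For a fixed parallelogram $\mathcal R$, the lower limit as $\lambda\to\infty$ of the probability of crossing $\lambda\mathcal R$ at density $\frac12+Mq_\lambda$ tends to one as $M\to\infty$.
\end{enumerate}

We also need the stability theorem of Garban, Pete and Schramm \cite[\S8]{GPS}. An \emph{almost crossing} of $\lambda\mathcal R$, with tolerance $\beta$, is a path in the $\beta\lambda$-neighborhood of $\lambda\mathcal R$ that comes within $\beta\lambda$ of the two sides to be joined.
\begin{enumerate}
\item[(P5)] Fix $M$, $\mathcal R$ and a small $\beta>0$. Let $\sigma$ be a critical coloring, and let $\mathcal X$ be an independent Bernoulli set of sites with density at most $Mq_\lambda$. Consider pairs of colorings $\sigma',\sigma''$ that agree with $\sigma$ off $\mathcal X$, and agree with each other at all sites having four alternating arms to distance $\mu\lambda$ in $\sigma$. The probability that, for some such pair, $\sigma'$ has a black crossing of $\lambda\mathcal R$ while $\sigma''$ has no black almost crossing tends to zero if $\lambda\to\infty$ and then $\mu\to0$. The same holds for white.
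\end{enumerate}

\subsection{Theorems}
The first statement describes individual streamlines. It is proved in Appendices \ref{app:count} and \ref{app:length}.

\begin{prop}\label{prop:reg}
For each $h$, the following properties hold with overwhelming probability for all $1\le r\le\lambda^2$.
\begin{enumerate}
\item[(a)] Every disc of radius $r$ meets $\preceq r^{7/4}$ triangles visited by loops of diameter at least $r$. It contains $\preceq r^{3/4}$ sites with $\rho(z)\ge r$.
\item[(b)] The number $n$ of steps of any arc of diameter $r$ satisfies $r^{7/4}\preceq n\preceq r^{7/4}$.
\item[(c)] If $r\ge\lambda^{\delta/2}\xi(h)$, then no loop has diameter $r$ or more.
\end{enumerate}
\end{prop}

By \eqref{eq:tau} and Cauchy--Schwarz, the expected area covered by levels at which an overwhelming event fails is negligible. All functions that we integrate over the torus are bounded by a power of $\lambda$. We may therefore assume such events at every level under consideration. By (P1) and (P2) we also have
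\begin{equation}\label{eq:tail}
\int\Pb(\Delta\text{ lies on a level-$h$ loop of diameter}\ge R)\,dh\preceq R^{-3/4}R^{-1/4}=R^{-1}
\end{equation}
for $1\le R\le\lambda$.

The second statement says that large streamlines are linked through many saddles. Tile the torus by lattice rhombi of side $\lambda$, called \emph{cells}. Let $Q_b$ be the $5\times5$ block of cells centered at the cell $b$. A \emph{strand} is a component of the level set in $Q_b$. A \emph{contact} of two distinct strands, each of diameter at least $r_0$, is a site $z\in Q_b$ at distance at least $r_0$ from $\partial Q_b$ such that both strands meet $H_z$. Given $c_0>0$, a \emph{principal arc} of $b$ is an arc of diameter at least $c_0\lambda$ in the central $3\times3$ block.

\begin{defn}
The cell $b$ is \emph{good} at level $h$ if the following two conditions hold.
\begin{enumerate}
\item The cell itself contains a principal arc.
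\item For every set $S$ of at most $\lambda^{3/4-\delta}$ sites, any two strands containing principal arcs are joined by a chain of strands in which consecutive members have a contact outside $S$.
\end{enumerate}
\end{defn}

\begin{prop}\label{prop:good}
There is $c_0>0$ such that the following event is overwhelming for $|h|\le h_0$: every set of bad cells connected through sides or corners has at most $\lambda^\delta$ members.
\end{prop}

This is proved in Appendix \ref{app:contacts}. Now let $u$ be the first component of $\mathbf u$. On the torus, define
\[
D_\eta=\int_0^\infty e^{-\eta t}\,\E\bigl[u(X_0,\omega(0))\,u(X_t,\omega(t))\bigr]\,dt .
\]

\begin{thm}\label{thm:res}
For small $\eps$, $\ \lambda^{-3/4}\preceq D_\eta\preceq\lambda^{-3/4}$.
\end{thm}

We show in \S\ref{sec:block} that $|D(\eps)-D_\eta|\le C\eps$. Since $\delta$ is arbitrary, Theorem \ref{thm:main} follows.

\section{Augmented space analysis}\label{sec:aug}

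\subsection{The generator}
The augmented space is the space of square integrable functions of $(x,\omega)$. We write $\av{f}$ for the average over both variables, and $\av{f,g}=\av{fg}$. The frozen flow $Y_s$ preserves area, so its generator $A$ is skew adjoint.

Let $\omega^z$ be $\omega$ with the value at $z$ resampled. Put $f^z(x,\omega)=f(x,\omega^z)$ and $\nabla_zf=f^z-f$. Averages include the resampled value. If $\E_z$ denotes integration over $\omega_z$, then
\[
B=\sum_z(1-\E_z),\qquad \Dir(f):=\av{f,Bf}=\tfrac12\sum_z\av{|\nabla_zf|^2}.
\]
On the torus $B$ is bounded, and the process $(X_t,\omega(t))$ has generator $A-\eps B$. Define the corrector and the corrected coordinate by
\[
\chi=(\eta+\eps B-A)^{-1}u,\qquad \Phi=x_1+\chi .
\]
The function $\Phi$ lives on the plane and has periodic increments. We have $|\chi|\le C/\eta$, and $\chi$ is invariant under joint lattice translations of $x$ and $\omega$. Moreover
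\begin{equation}\label{eq:energy}
A\Phi=(\eta+\eps B)\chi,\qquad D_\eta=\av{u,\chi}=\eta\|\chi\|^2+\eps\Dir(\chi)>0 .
\end{equation}
By Cauchy--Schwarz, every $w$ in the augmented space satisfies
\begin{equation}\label{eq:test}
|\av{w,A\Phi}|\le D_\eta^{1/2}\bigl(\eta\|w\|^2+\eps\Dir(w)\bigr)^{1/2}.
\end{equation}

\subsection{Block decomposition and diffusive scaling}\label{sec:block}
The operator $B$ vanishes on functions of $x$ alone and is at least one on their orthogonal complement. As in \cite{S}, the undamped block is controlled through its coupling to the damped block.

\begin{lem}\label{lem:block}
We have $\|\chi\|\le C/\eps$, uniformly in the size of the torus and with $\eta$ replaced by any number in $(0,1]$.
\end{lem}

\begin{proof}
Write $\chi=f+\chi^\perp$, where $f(x)=\E\chi(x,\cdot)$. Since $\E u(x,\cdot)=0$, eq.\ \eqref{eq:energy} gives $\eps\|\chi^\perp\|^2\le\|u\|\|\chi^\perp\|$. Thus $\|\chi^\perp\|\le C/\eps$.

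Let $\mathbf v(x)$ be a smooth vector field supported in the interiors of the triangles, and put $w=\mathbf v\cdot\mathbf u$. Then $Bw=w$ and $Aw=\sum_{i,j}\mathbf u_i\mathbf u_j\partial_i\mathbf v_j$. By symmetry $\E\,\mathbf u_i\mathbf u_j=c\delta_{ij}$ with $c>0$. Testing the equation for $\chi$ against $w$ gives
\[
c\av{\operatorname{div}\mathbf v,f}=\av{w,u}-(\eta+\eps)\av{w,\chi^\perp}-\av{Aw,\chi^\perp}.
\]
The right side is at most $C\|\mathbf v\|_{H^1}/\eps$ in absolute value.

The correctors of the two components of $\mathbf u$ transform as a vector under rotation by $2\pi/3$ about the center of a triangle. Hence $f$ has mean zero on each triangle. By Bogovskii's theorem \cite{B}, $f=\operatorname{div}\mathbf v$ for a field that lies in $H^1_0$ of each triangle and satisfies $\|\mathbf v\|_{H^1}\le C\|f\|$. By approximation, $\|f\|\le C/\eps$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exist}]
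Let $P_t$ be the contraction semigroup of the infinite system, acting on translation invariant functions of $(x,\omega)$. Since the speed is bounded, the infinite and periodic systems agree up to time $cN$. Letting the period tend to infinity in Lemma \ref{lem:block}, we find that
\[
\chi_\zeta=\int_0^\infty e^{-\zeta t}P_tu\,dt
\]
has norm at most $C/\eps$ for $0<\zeta\le1$. Any weak limit point $\chi_0$ as $\zeta\to0$ satisfies $\int_0^tP_su\,ds=(1-P_t)\chi_0$. The map $\omega\mapsto-\omega$ reverses the flow, so the same statements hold for the adjoint semigroup, with vectors $\chi_\zeta^*$ and $\chi_0^*$.

Put $D(\eps)=\av{u,\chi_0}$. Then
\[
\E(X_t-X_0)_1^2=2\int_0^t\av{u,(1-P_s)\chi_0}ds=2D(\eps)t-2\av{(1-P_t^*)\chi_0^*,\chi_0}.
\]
The last term is $O(\eps^{-2})$. By rotation symmetry the second coordinate has the same second moment.
\end{proof}

Taking the Laplace transform of the identity for $\chi_0$ gives
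\[
D(\eps)-\av{u,\chi_\eta}=\eta\av{\chi_\eta^*,\chi_0}=O(\eps).
\]
Periodization changes $\av{u,\chi_\eta}$ by $O(\eta^{-1}e^{-c\eta N})$, which is negligible. Thus $|D(\eps)-D_\eta|\le C\eps$.

\subsection{Response of the frozen resolvent to the noise}
Let
\[
Kf=(1-TA)^{-1}f=\int_0^\infty T^{-1}e^{-s/T}f\circ Y_s\,ds .
\]
For each $\omega$ this is a Markov kernel $K(x,dy)$ that preserves area. Times $s$ of order $N$ carry negligible weight, so we need not distinguish the kernel on the torus from its lift to the plane.

Let $d_z(x)$ be the total variation distance between $K(x,\cdot)$ and $K^z(x,\cdot)$. Let $R(x)$ be the smaller of $\lambda$ and the diameter of the loop through $x$. The weight $\kappa=R/\lambda$ is constant along $Y_s$. By \eqref{eq:tau}, \eqref{eq:tail} and Proposition \ref{prop:reg}(c),
\begin{equation}\label{eq:kappa}
\av\kappa\preceq\lambda^{-1}.
\end{equation}

\begin{lem}\label{lem:infl}
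We have
\[
\sum_z\av{\max(\kappa,\kappa^z)^2d_z+|\nabla_z\kappa|^2}\preceq\lambda^{-1/4}.
\]
The same bound holds for the backward kernel $K^*$.
\end{lem}

\begin{proof}
The pair $(\omega,\omega^z)$ is exchangeable. At the cost of a factor two, we may therefore keep only the terms with $\kappa\ge\kappa^z$. A term vanishes unless the loop through $x$ meets $H_z$. Hence the points with $R\le\lambda^\delta$ contribute $\preceq\lambda^{-2}$. All other points lie at levels $|h|\le1/2$, by Proposition \ref{prop:reg}(c).

The orbits of $x$ in $\omega$ and $\omega^z$ agree until the first time $s_0$ at which they reach $H_z$. Thus $d_z\le e^{-s_0/T}$. If $\kappa>\kappa^z$, this common initial arc has diameter less than $\lambda$. By Proposition \ref{prop:reg}(b), it is therefore enough to consider the sites whose hexagons meet an initial arc $I$ of the orbit, where $I$ has $\preceq R^{7/4}$ steps and diameter $\preceq R$.

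Call such a site \emph{near} if $\rho(z)\ge\min(R,|x-z|)$. Grouping the sites dyadically by $|x-z|$ and using Proposition \ref{prop:reg}(a), we see that there are $\preceq R^{3/4}$ near sites. Each contributes at most $2\kappa^2$.

If $z$ is not near, then $x$ lies on the only outer arc at $z$ that goes farther than $\rho(z)$. In either environment, the loop through $x$ consists of this arc and an excursion within distance $\rho(z)$ of $z$. Each excursion is made of at most two outer arcs and of steps in $H_z$. It therefore has $\preceq\rho(z)^{7/4}$ steps. Also $|\nabla_z\kappa|\le C\kappa\rho(z)/R$.

Let $\ell$ and $\ell^z$ be the durations of the two excursions. On a loop of period $L$ the kernel has density
\[
\frac{e^{-s/T}}{T(1-e^{-L/T})},\qquad 0\le s<L .
\]
The environment with the longer excursion has the smaller density at every point of the common arc. So $d_z$ is at most the mass that its kernel gives to its excursion. Writing $L$ for the period in $\omega$, we obtain
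\[
d_z\le C\,\frac{\ell+\ell^z}{\min(T,L)}\preceq(\ell+\ell^z)R^{-7/4}.
\]

Now write $dx=dh\,ds$ and condition on the colors of $\omega$ and $\omega^z$ at level $h$. The colors determine all the step counts, and all the distances up to a bounded error. By \eqref{eq:tau}, the product of $\ell+\ell^z$ with the time spent in the triangle of $x$ has conditional mean $\preceq\rho(z)^{7/4}$. A site that is not near therefore contributes $\preceq\kappa^2(\rho(z)/R)^{7/4}$ on average.

By Proposition \ref{prop:reg}(b), for $r\le R$ the arc $I$ is covered by $\preceq(R/r)^{7/4}$ discs of radius $r$. By part (a), it meets the hexagons of $\preceq(R/r)^{7/4}r^{3/4}$ sites with $r\le\rho(z)<2r$. Summing over dyadic $r$ again gives $\preceq\kappa^2R^{3/4}$. Finally, by \eqref{eq:tail}, the full average is
\[
\preceq\sum_{R\le\lambda\ \mathrm{dyadic}}R^{-1}(R/\lambda)^2R^{3/4}\preceq\lambda^{-1/4}.
\]
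The map $\omega\mapsto-\omega$ exchanges $K$ and $K^*$.
\end{proof}

\section{Proof of Theorem \ref{thm:res}}\label{sec:proof}

Define $\vartheta>0$ by $D_\eta=\lambda^{-3/4}\vartheta^2$. We must show that $1\preceq\vartheta\preceq1$. Put
\[
F=K\Phi,\qquad G=F-\Phi,\qquad\text{so that}\qquad AF=G/T .
\]
We first show that $F$ varies by about $\lambda\vartheta$ among the large streamlines of a cell. Both bounds will follow from this estimate.

\subsection{Variation along streamlines}

\begin{lem}\label{lem:along}
We have $\av{\kappa|G|}\preceq\vartheta$.
\end{lem}

\begin{proof}
Let $a=\lambda\vartheta$. Define $\Psi$ by $\Psi(0)=0$ and $\Psi'(v)=\max(-a,\min(v,a))$. Then $a|v|\le\Psi(v)+a^2/2$.

Put $J_s=\Phi\circ Y_s-\Phi$. Since $\kappa$ is invariant under the flow, $\av{\kappa,A\Psi(J_s)}=0$. Therefore
\[
\frac{d}{ds}\av{\kappa\Psi(J_s)}=\av{\kappa\Psi'(J_s),(A\Phi)\circ Y_s}=\av{\kappa\Psi'(J_s),A\Phi}.
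\]
Multiply by $e^{-s/T}$ and integrate. Since $G=\int_0^\infty T^{-1}e^{-s/T}J_s\,ds$, we get
\begin{equation}\label{eq:along}
a\av{\kappa|G|}\le T\av{w,A\Phi}+\tfrac12a^2\av\kappa,
\end{equation}
where
\[
w(x)=\kappa(x)\int K(x,dy)\,\Psi'\bigl(\Phi(y)-\Phi(x)\bigr).
\]

The function $\Psi'$ is bounded by $a$ and has Lipschitz constant one. Hence $|w|\le a$ and
\[
|\nabla_zw|\le|\nabla_z\chi|+K|\nabla_z\chi|+a|\nabla_z\kappa|+2a\max(\kappa,\kappa^z)d_z .
\]
The kernel $K$ is a contraction on $L^2(dx)$. By Lemma \ref{lem:infl} and \eqref{eq:energy},
\[
\eta\|w\|^2+\eps\Dir(w)\preceq\eps\Dir(\chi)+\eps a^2\lambda^{-1/4}\preceq D_\eta .
\]
Here we used $\eps\asymp\lambda^{-5/2}$. By \eqref{eq:test} and \eqref{eq:kappa}, the right side of \eqref{eq:along} is $\preceq TD_\eta+a^2/\lambda=2\lambda\vartheta^2$.
\end{proof}

\subsection{Variation between streamlines}
For a level $|h|\le h_0$ and a cell $b$, put
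\[
U_b=\frac1T\int_{Q_b\cap\{\psi=h\}}\kappa|G|\,ds .
\]
Since $AF=G/T$, the total variation of $F$ along all strands of diameter at least $r_0/4$ is $\preceq U_b$. By Lemma \ref{lem:along} and translation invariance,
\begin{equation}\label{eq:U}
\int_{-h_0}^{h_0}\E U_b\,dh\preceq\lambda^2T^{-1}\vartheta=\lambda^{1/4}\vartheta .
\end{equation}
If $b$ is bad, put $W_b=U_b$. If $b$ is good, let $W_b$ be $U_b$ plus the oscillation of $F$ over the union of the principal arcs of $b$.

\begin{lem}\label{lem:across}
We have $\int_{-h_0}^{h_0}\E W_b\,dh\preceq\lambda^{1/4}\vartheta$.
\end{lem}

\begin{proof}
Let $b$ be good. In this proof we consider only strands of diameter at least $r_0$. For a contact $z$, let $j_z$ be the oscillation of $F$ over the points of these strands in $H_z$.

Take a number $\theta$ between two values of $F$ on principal arcs. The values attained by $F$ on strands form a set of measure $\preceq U_b$. If $\theta$ is outside this set, then each strand lies entirely in $\{F>\theta\}$ or entirely in $\{F<\theta\}$. Since $b$ is good, more than $\lambda^{3/4-\delta}$ sites are contacts between the two classes. Integrating over $\theta$ gives
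\begin{equation}\label{eq:coarea}
W_b\preceq U_b+\lambda^{-3/4}\sum_{z\ \mathrm{contact}}j_z .
\end{equation}

Let $z$ be a contact of the strands $\gamma$ and $\gamma'$. A \emph{leg} is an end piece of an outer arc, running from $\partial H_z$ until it first reaches distance $r_0/3$ from $z$. Each of the two strands has at least two legs, so there are four or six legs in all. They are joined in pairs inside the disc of radius $r_0/3$.

We claim that changing the color of $z$ joins a leg of $\gamma$ to a leg of $\gamma'$. Number the ends on $\partial H_z$ cyclically. With four ends, the color change exchanges the pairings $12,34$ and $23,41$. With six ends, it exchanges $12,34,56$ and $23,45,61$. If all six ends belong to legs, every old pair becomes linked to each of the other two. If only four do, a short outer arc joins the other two ends. By planarity these ends are adjacent, say $5$ and $6$. The induced pairings of the legs are then again $12,34$ and $23,41$. This proves the claim.

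Suppose that resampling changes the color of $z$, which has probability at least $1/4$. Let $\alpha\subset\gamma$ and $\alpha'\subset\gamma'$ be two legs that become joined. They are common to both environments, and their durations are $\succeq T$ by Proposition \ref{prop:reg}(b). We compare time averages over them.
\begin{enumerate}
\item Since $\Phi=F-G$, the average of $\Phi$ over $\alpha$ differs by $\preceq U_b$ from every value of $F$ on $\gamma$. The same holds for $\alpha'$ and $\gamma'$.
\item The two legs lie on one strand of $\omega^z$. So the averages of $\Phi^z$ over them differ by $\preceq U_b^z$.
\item On each leg, the averages of $\Phi$ and $\Phi^z$ differ by $\preceq T^{-1/2}e_z$, where
\[
e_z^2=\int_{\{\psi_\omega=h\}}|\nabla_z\chi|^2\,ds .
\]
\end{enumerate}
Let $\E'$ denote the average over the resampled value. We have shown that
\[
j_z\preceq U_b+\E'\bigl(U_b^z+T^{-1/2}e_z\bigr).
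\]

Every contact has $\rho(z)\ge r_0/3$. There are $\preceq\lambda^{3/4}$ such sites in $Q_b$, and this condition does not involve $\omega_z$. Exchanging $\omega$ and $\omega^z$ therefore turns the sum of the terms $U_b^z$ into a sum of terms $U_b$. From \eqref{eq:coarea} and Cauchy--Schwarz,
\[
\E W_b\preceq\E U_b+\lambda^{-3/8}T^{-1/2}\Bigl(\sum_{z\in Q_b}\E e_z^2\Bigr)^{1/2}.
\]
By translation invariance and \eqref{eq:energy},
\[
\int\E e_z^2\,dh\le C\Dir(\chi)\le C\lambda^{7/4}\vartheta^2
\]
for each $z$. The integral of the last term over $|h|\le h_0$ is thus
\[
\preceq\lambda^{-3/8}\lambda^{-7/8}h_0^{1/2}\bigl(\lambda^2\lambda^{7/4}\vartheta^2\bigr)^{1/2}\preceq\lambda^{1/4}\vartheta .
\]
Together with \eqref{eq:U}, this proves the lemma.
\end{proof}

\subsection{The lower bound}
Fix $|h|\le h_0$ and lift the cells to the plane. By Proposition \ref{prop:good} and planar duality, with overwhelming probability the good cells have a periodic cluster $\mathcal C$, connected through sides, whose holes have diameter $O(\lambda^{1+\delta})$. Two cells of $\mathcal C$ can be joined within $\mathcal C$ by following a straight line and going around the holes.

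Assign to each cell of $\mathcal C$ the value of $F$ at a point of a principal arc in that cell. Assign to every other cell the value of a nearest cell of $\mathcal C$. Make these choices periodically, and interpolate with a smooth partition of unity at scale $\lambda$. This gives a function $\varphi$ such that $\varphi-x_1$ is periodic.

Let $W(x)$ be the sum of $W_b$ over the cells within distance $\lambda^{1+2\delta}$ of $x$. An arc chosen in one cell is principal for its neighbors as well. Hence the values of adjacent cells $b,b'\in\mathcal C$ differ by at most $W_b$, and
\begin{equation}\label{eq:grad}
|\nabla\varphi|\preceq W/\lambda .
\end{equation}

Call a loop \emph{long} if its diameter is at least $\lambda^{1+2\delta}$. Starting from any of its points, a long loop reaches a cell of $\mathcal C$ within distance $O(\lambda^{1+\delta})$. It passes through that cell along a principal arc. Therefore
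\begin{equation}\label{eq:close}
|F-\varphi|\preceq W\quad\text{on long loops}.
\end{equation}

The spatial mean of $\partial_1\varphi$ is one. So \eqref{eq:grad} implies $\lambda\preceq\E W_b$ for every $|h|\le h_0$. By Lemma \ref{lem:across}, $h_0\lambda\preceq\lambda^{1/4}\vartheta$. That is, $1\preceq\vartheta$.

\subsection{The upper bound}
Since $\chi=F-x_1-G$, we have
\begin{equation}\label{eq:split}
D_\eta=\av{u,F-x_1}-\av{u,G}.
\end{equation}
We show that both terms are $\preceq\lambda^{-3/4}\vartheta$ in absolute value.

\subsubsection{The second term}
We have $G=TKA\Phi$. Hence $\av{u,G}=\av{g,A\Phi}$, where
\[
g(x)=TK^*u(x)=\int K^*(x,dy)\,(x_1-y_1).
\]
By Proposition \ref{prop:reg}(b), $|x-y|\preceq\lambda\kappa(x)$ outside a set of negligible $K^*$-measure. The same holds in the environment $\omega^z$. So $|\nabla_zg|\preceq\lambda\max(\kappa,\kappa^z)d_z$, where $d_z$ now refers to $K^*$. Lemma \ref{lem:infl} gives $\Dir(g)\preceq\lambda^{7/4}$. Also $\eta\|g\|^2\le C\eta T^2\le C\lambda^{-4}$. By \eqref{eq:test},
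\[
|\av{u,G}|\preceq D_\eta^{1/2}(\eps\lambda^{7/4})^{1/2}\preceq\lambda^{-3/4}\vartheta .
\]

\subsubsection{Short loops}
Since $dx=dh\,ds$ and $u\,ds=dx_1$ along a streamline, the first term of \eqref{eq:split} is the expectation, per unit area, of
\[
\int dh\sum_{\text{loops at level }h}\oint(F-x_1)\,dx_1 .
\]
Let $y$ be a point on a loop that is not long. Then
\[
\oint(F-x_1)\,dx_1=-\oint(x_1-y_1)\,dF,
\]
and $|x-y|\preceq\lambda\kappa$ on the loop. By Lemma \ref{lem:along}, these loops contribute
\[
\preceq\lambda T^{-1}\av{\kappa|G|}\preceq\lambda^{-3/4}\vartheta .
\]

\subsubsection{Long loops}
By (P2) and Proposition \ref{prop:reg}(c), long loops occur only for $|h|\le h_0$. Write $F-x_1=(\varphi-x_1)+(F-\varphi)$.

The loops at level $h$, taken together, form the oriented boundary of $\{\psi>h\}$. The short loops around a given point are nested and alternate in orientation, so their total winding number is $0$ or $\pm1$. The long loops therefore form the boundary of a function bounded by two. Green's formula and \eqref{eq:grad} give
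\begin{equation}\label{eq:green}
\Bigl|\sum_{\rm long}\oint(\varphi-x_1)\,dx_1\Bigr|\le2\int|\partial_2\varphi|\,dx\preceq\lambda\sum_bW_b .
\end{equation}

For the other part, cut the long loops into pieces with $n$ steps, where $T\preceq n\preceq T$. By Proposition \ref{prop:reg}, each piece has diameter $\preceq\lambda$, and each cell meets $\preceq1$ pieces. Parametrize a piece as $y(s)$, with unit time per step. Proposition \ref{prop:reg}(b) gives
\[
|y(s)-y(s')|\preceq|s-s'|^{4/7}.
\]
Let $W_*$ be the maximum of $W$ on the convex hull of the piece. Since $4/7>1/2$, Young's inequality for Stieltjes integrals \cite{Y} applies. With \eqref{eq:grad} it yields
\[
\Bigl|\int\bigl(\varphi(y(s))-\varphi(y(0))\bigr)\,dy_1(s)\Bigr|\preceq\frac{W_*}\lambda\,n^{8/7}\preceq\lambda W_* .
\]
The total variation of $F$ along the piece is $\preceq W_*$. Integration by parts gives the same bound with $F$ in place of $\varphi$. By \eqref{eq:close}, the remaining term $(F-\varphi)(y(0))\int dy_1$ is also $\preceq\lambda W_*$. Summing over the pieces, we obtain the bound \eqref{eq:green} for $F-\varphi$ as well.

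By Lemma \ref{lem:across}, the long loops contribute
\[
\preceq\lambda^{-1}\int_{-h_0}^{h_0}\E W_b\,dh\preceq\lambda^{-3/4}\vartheta .
\]
Thus \eqref{eq:split} gives $\lambda^{-3/4}\vartheta^2\preceq\lambda^{-3/4}\vartheta$, and so $\vartheta\preceq1$. This proves Theorem \ref{thm:res}, and with it Theorem \ref{thm:main}. \qed

\appendix

\section{Counting sites with long arms}\label{app:count}

We prove the upper bounds in Proposition \ref{prop:reg}. The moment method is standard; compare \cite{Kiss} for one arm.

Fix $j\in\{2,4\}$ and put $a=a_j-\beta$. Let $Z$ be the number of sites in a disc of radius $r$ that have $j$ alternating arms from distance two to distance $r/4$. Given distinct sites $z_1,\dots,z_k$ in the disc, order them so that each is as far as possible from the set of its predecessors. Let $d_i$ be this distance, and put $d_1=2r$ and $d_{k+1}=1$. The $d_i$ are nonincreasing.

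For $l\le i\le k$, consider the annulus with center $z_l$ and radii $4d_{i+1}$ and $d_i/8$, whenever it is nondegenerate. For fixed $i$ the outer discs are disjoint, because $z_1,\dots,z_i$ are $d_i$-separated. Every site of the list is within $d_{i+1}$ of one of $z_1,\dots,z_i$, so the annuli with larger index lie inside the holes. By independence and (P1), all $k$ sites have the required arms with probability at most
\begin{equation}\label{eq:kpoint}
C_k\prod_{i=1}^k(d_{i+1}/d_i)^{ia}=C_k\prod_{i=1}^kd_i^{-a}.
\end{equation}
Since $a<2$, summing over the positions gives $\E Z^k\le C_kr^{k(2-a)}$.

Take $\beta=\delta/4$ and $k$ large. Markov's inequality and a union bound over discs prove (a). Every step of an arc of diameter $r$ lies on a loop of diameter at least $r$, so the upper bound in (b) follows. Part (c) follows from (P2) and a union bound.

\section{A lower bound on the length of a streamline}\label{app:length}

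We prove the lower bound in Proposition \ref{prop:reg}(b). We may assume $r\ge\lambda^{10\delta}$. Put $\varrho=r\lambda^{-2\delta}$. By part (c) we may also assume $\varrho\le\xi(h)$.

Starting from a given triangle, follow the interface as a path $\gamma$ on the dual lattice, revealing colors as needed. Let $B_j$ be the square of half side $20j\varrho$ centered at the starting point. Put $m=\varrho^{7/4}\lambda^{-\delta}$. We claim that, given the exploration up to the first visit to $\partial B_j$, the probability of reaching $\partial B_{j+1}$ in fewer than $m$ further steps is at most $1-\lambda^{-\delta}$.

The claim is sufficient. An arc of diameter $r$ crosses at least $c\lambda^{2\delta}$ of these shells around its starting point. So the probability that it has fewer than $m$ steps is at most $e^{-c\lambda^\delta}$. A union bound over the starting points completes the proof.

To prove the claim, choose coordinates in which the tip is at the origin and $B_j\subset\{x_2\le0\}$. Sites with $x_2>2$ are unrevealed. Consider two corridors, described in polar coordinates.
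\begin{enumerate}
\item In $\Gamma_1$ the radius lies in $(2\varrho,3\varrho)$ and the angle increases from $2\pi/3$ to $13\pi/6$.
\item In $\Gamma_2$ the radius lies in $(5\varrho,6\varrho)$ and the angle decreases from $\pi/3$ to $-7\pi/6$.
\end{enumerate}
They are disjoint and avoid the upward ray from the tip. The first $\pi/6$ of each corridor is its \emph{mouth}, and is unrevealed. Every lengthwise crossing of $\Gamma_i$ meets $\gamma$, and hence a revealed site.

Take an auxiliary percolation with density $(1-|h|)/2$. By RSW it crosses $\Gamma_i$ lengthwise with probability at least $c$. The first revealed site on such a crossing is black or white. Both colors have density at least $(1-|h|)/2$. Hence there is a color $c_i$ for which the following event $E_i$ has conditional probability at least $c/2$: a path of unrevealed sites of color $c_i$ runs in $\Gamma_i$ from its beginning to a revealed site $v_i$ of the same color.

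Suppose that $E_1$ and $E_2$ occur, and that a path in the upper half plane links the two paths in their mouths. We then have a lattice path from $v_1$ to $v_2$ that crosses the upward ray an odd number of times. Close it up using the explored part of $\gamma$ and halves of two edges already crossed. The resulting closed curve separates the tip from $\partial B_{j+1}$. The interface can pass through it only at an edge of the lattice path where the color changes.

If $c_1=c_2$, then by RSW and FKG there is probability at least $c$ that $E_1$ and $E_2$ occur with a link of that color. In that case the interface never reaches $\partial B_{j+1}$.

If $c_1\ne c_2$, consider the edges within distance $\varrho/2$ of the point $(0,4\varrho)$. Let $Z$ count those whose two ends are connected, by paths of colors $c_1$ and $c_2$ in the upper half plane, to radial crossings of the respective mouths. On $E_1\cap E_2$ the interface must cross every one of these edges before it reaches $\partial B_{j+1}$. By (P3) and Appendix \ref{app:count}, for any $\beta>0$,
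\[
\E\bigl(Z\,1_{E_1\cap E_2}\bigr)\ge c_\beta\varrho^{7/4-\beta},\qquad \E Z^2\le C_\beta\varrho^{7/2+2\beta}.
\]
Take $\beta=\delta/20$ and recall that $\varrho\le\lambda^2$. By the Paley--Zygmund inequality, the event $E_1\cap E_2\cap\{Z\ge m\}$ has probability at least $\lambda^{-\delta}$. This proves the claim.

\section{Contacts between streamlines}\label{app:contacts}

We prove Proposition \ref{prop:good}. Goodness of $b$ depends only on the environment in $Q_b$. By the Peierls argument for finitely dependent events, it suffices to make the probability that $b$ is bad smaller than a fixed constant, uniformly for $|h|\le h_0$ and large $\lambda$.

By (P2), $\lambda\le\xi(h)$. Applying RSW in many disjoint boxes, we see that $b$ contains a principal arc with probability as close to one as we wish, provided $c_0$ is small. Fix such a $c_0$. For the second condition we use sprinkling, in the manner of \cite{ACCFR}.

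Choose finitely many long thin parallelograms, parallel to the sides of $Q_b$, and a tolerance $\beta$, with the following property. Whatever almost crossings of them are chosen, their union is a connected grid that stays at distance $\lambda/4$ from $\partial Q_b$ and cuts the central $3\times3$ block into pieces of diameter less than $c_0\lambda$. Such a grid meets every principal arc.

Let $\sigma^h$ be the coloring at level $h$. If the second condition fails, choose a set $S$ witnessing the failure, as a function of $\omega$. Otherwise put $S=\emptyset$. Let $\mathcal X_1$ be an independent Bernoulli set with density $Mq_\lambda$. Let $\mathcal Z$ consist of the sites of $\mathcal X_1\cap Q_b$ that have four alternating arms to distance $\mu\lambda$ in $\sigma^0$. If $M$ is large, then $\mu$ is small, and then $\lambda$ is large, each of the following events has probability as close to one as we wish.
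\begin{enumerate}
\item \emph{The set $\mathcal Z$ is disjoint from $S$.} Indeed, $Mq_\lambda\lambda^{3/4-\delta}\to0$.
\item \emph{Distinct sites of $\mathcal Z$ are at least $2r_0$ apart.} By \eqref{eq:kpoint} with $k=2$, the expected number of closer pairs is at most $q_\lambda^2(\lambda r_0)^{3/4}\lambda^{o(1)}\to0$.
\item \emph{Making $\mathcal Z$ white in $\sigma^h$ produces a white grid, and making it black produces a black grid.} Making all of $\mathcal X_1$ white gives white density at least $\frac12+Mq_\lambda/3$, so by (P4) all the parallelograms are crossed. Now apply (P5) to $\sigma^0$ and
\[
\mathcal X=\mathcal X_1\cup\{z:|\omega_z|\le h_0\}.
\]
This set is independent of $\sigma^0$ and has density at most $2Mq_\lambda$. The two recolorings of $\sigma^h$ form a pair as in (P5). The same argument applies to black.
\end{enumerate}

We show that on these events any two strands $\gamma,\gamma'$ containing principal arcs are joined by contacts outside $S$. This excludes a failure of the second condition.

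Call the components of $Q_b\setminus\{\psi=h\}$ \emph{clusters}. Each strand separates $Q_b$. The clusters are therefore the vertices of a tree whose edges are the strands. Let $\gamma=\gamma_0,\dots,\gamma_n=\gamma'$ be the path between the two strands in this tree. Each intermediate $\gamma_i$ separates $\gamma$ from $\gamma'$. It has diameter at least $r_0$, since otherwise one of its sides would have diameter $O(r_0)$ and could not contain a principal arc.

It remains to join $\gamma_i$ to $\gamma_{i+1}$. These strands border a common cluster $\mathcal K$, say a black one. Each component of $Q_b\setminus\mathcal K$ is bordered by exactly one strand. The components bordered by $\gamma_i$ and $\gamma_{i+1}$ contain $\gamma$ and $\gamma'$ respectively, so the white grid connects them.

The grid can enter $\mathcal K$ only along edges incident to sites of $\mathcal Z$, and no two such sites are adjacent. We thus obtain a chain of components of $Q_b\setminus\mathcal K$ in which the strands bordering consecutive members meet a common hexagon $H_z$, with $z\in\mathcal Z$ on the grid. In a shortest such chain, the components are distinct and so are the sites. Each intermediate strand meets the hexagons of two different sites of $\mathcal Z$, and so has diameter at least $r_0$. The sites of the chain are therefore contacts, and none of them belongs to $S$. \qed

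\end{document}
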